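\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,xspace}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=purple]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}{Result}

\newcommand{\setcover}{\textsc{SetCover}\xspace}
\newcommand{\domset}{\textsc{DominatingSet}\xspace}
\newcommand{\local}{\textsc{Local}\xspace}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ho}{\hat{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Est}{\mathrm{Est}}
\newcommand{\lev}{\mathrm{lev}}

\title{Faster Massively Parallel Set Cover\\ and the Locality of Covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
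\maketitle

\begin{abstract}
We study \setcover with sets of size at most $\Delta$ and elements of frequency at most $f$. In the MPC model with sub-linear space per machine, Dhulipala, Dinitz, \L\k{a}cki and Mitrovi\'c solved the unweighted problem within a factor of $(1+\eps)H_\Delta$ in $\ho(\log\Delta\sqrt{\log f})$ rounds, and within a factor of $(1+\eps)f$ in $\ho(\sqrt{\log\Delta}+\log f)$ rounds.\footnote{$\ho(\cdot)$ hides $\mathrm{poly}\log\log n$ factors.}

We reduce the first bound to
\[
\ho\Big(\sqrt{\log\Delta\log f}+\min\Big\{\log^2 f,\ \frac{\log\Delta\log f}{\sqrt{\log(\Delta f)}}\Big\}\Big)
\]
and the second to $\ho(1+\sqrt{\log\Delta/\log f})$. We also give an $O(\log\Delta)$-approximation in $o(\log^{3/2}n)$ rounds on all inputs. These algorithms use near-linear total space and extend to weighted sets.

Like their predecessors, our algorithms compress about $\log\Delta\cdot\log f$ local steps. We prove that this many steps are necessary, up to $\log\log$ factors. In particular, a polylogarithmic approximation of minimum dominating set takes $\Omega((\log\Delta/\log\log\Delta)^2)$ rounds in the \local model. This is the square of the lower bound of Kuhn, Moscibroda and Wattenhofer, and it nearly matches their upper bound.
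\end{abstract}

\section{Introduction}

Few problems have been studied in as many models of computation as \setcover. Sequentially, the greedy algorithm approximates it within the harmonic number $H_\Delta$, where $\Delta$ is the largest set size. The primal-dual algorithm approximates it within $f$, the largest number of sets that share an element.

Since the work of Berger, Rompel and Shor~\cite{BRS94}, parallel versions of the greedy algorithm have typically consisted of two nested loops. The outer loop runs through $O(\log\Delta)$ set sizes, and the inner loop decides which sets of the current size to take. Dhulipala, Dinitz, \L\k{a}cki and Mitrovi\'c~\cite{DDLM24} showed that the inner loop can simply sample sets with $O(\log f)$ increasing probabilities. They then compressed this loop to $\ho(\sqrt{\log f})$ rounds of Massively Parallel Computation (MPC). To the best of our knowledge, their round complexities are the best known.

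This leaves two questions. Can the two loops be compressed further? And are $\log\Delta\cdot\log f$ steps needed in the first place? We answer both in the affirmative, the second up to $\log\log$ factors.

\subsection{Our Contribution}

An instance is a bipartite graph of sets and elements, with $n$ vertices and $m$ edges. In the MPC model, machines of bounded space work in synchronous rounds, and in one round a machine sends and receives at most as much data as it can store. The space per machine is $O(n^\delta)$ in the \emph{sub-linear} regime, for any fixed $\delta\in(0,1)$, and $\tO(n)$ in the \emph{nearly-linear} regime.

\paragraph{\setcover in MPC.} Define
\begin{equation}\label{eq:R}
R(x,y)=\sqrt{xy}+\min\Big\{y^2,\ \frac{xy}{\sqrt{x+y}}\Big\}.
\end{equation}

\begin{result}[Theorems~\ref{thm:H}, \ref{thm:f}, \ref{thm:linear} and~\ref{thm:fast} rephrased]\label{res:mpc}
Fix $\eps>0$. The following can be computed with high probability using $\tO(m)$ total space:
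\begin{enumerate}
\item[(a)] a $(1+\eps)H_\Delta$-approximation in $\ho(R(\log\Delta,\log f))$ rounds in the sub-linear regime;
\item[(b)] a $(1+\eps)f$-approximation in $\ho(1+\sqrt{\log\Delta/\log f})$ rounds in the sub-linear regime;
\item[(c)] a $(1+\eps)H_\Delta$-approximation in $O(1+\log\min\{\Delta,f\}/\log\log n)$ rounds in the nearly-linear regime;
\item[(d)] an $O(\log\Delta)$-approximation in $O(\log^{3/2}n/\sqrt{\log\log n})$ rounds in the sub-linear regime.
\end{enumerate}
Parts (b) and (d) allow arbitrary weights. So does part (a), with $1+\log\Delta$ in place of $H_\Delta$.
\end{result}

\begin{table}[t]
\centering
\begin{tabular}{cccc}
\toprule
Space/Machine & Approx.\ Factor & Rounds in~\cite{DDLM24} & Rounds here\\
\midrule
$O(n^\delta)$ & $(1+\eps)H_\Delta$ & $\ho(\log\Delta\sqrt{\log f})$ & $\ho(R(\log\Delta,\log f))$\\
$O(n^\delta)$ & $(1+\eps)f$ & $\ho(\sqrt{\log\Delta}+\log f)$ & $\ho(1+\sqrt{\log\Delta/\log f})$\\
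$\tO(n)$ & $(1+\eps)H_\Delta$ & $O(\log\Delta)$ & $O(1+\log\min\{\Delta,f\}/\log\log n)$\\
$O(n^\delta)$ & $O(\log\Delta)$ & $O(\log^{3/2}n)$ & $O(\log^{3/2}n/\sqrt{\log\log n})$\\
\bottomrule
\end{tabular}
\caption{MPC algorithms for \setcover with $\tO(m)$ total space. The function $R$ is defined in~\eqref{eq:R}.}\label{tab:mpc}
\end{table}

Table~\ref{tab:mpc} compares these bounds with those of~\cite{DDLM24}. We always have $R(x,y)=O(x\sqrt y)$. If $\log f=\log^c\Delta$ with $c<1$, then (a) lowers the exponent of $\log\Delta$ from $1+c/2$ to
\[
\tfrac{1+c}{2}\ \text{ for } c\le\tfrac13,\qquad 2c\ \text{ for }\tfrac13\le c\le\tfrac12,\qquad \tfrac12+c\ \text{ for }\tfrac12\le c<1 .
\]
In (b), the round complexity decreases as $f$ grows. For large $f$, a bound of roughly $\log\Delta/\log f$ can be extracted from the trade-off in~\cite{KMW06}, and ours is its square root.

\paragraph{\setcover in \local.}
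The square-root speed-up of Ghaffari and Uitto~\cite{GU19} suggests a route to $\ho(\sqrt{\log n})$ rounds for all $\Delta$ and $f$: find an algorithm with $O(\log(\Delta f))$ local steps and compress it. We show that there is no such algorithm.

\begin{result}[Corollary~\ref{cor:lb} rephrased]\label{res:lb}
The following hold for randomized \local algorithms on unweighted inputs.
\begin{enumerate}
\item[(a)] A $\mathrm{poly}\log(\Delta f)$-approximation of \setcover takes $\Omega(\log\Delta\log f/(\log\log(\Delta f))^2)$ rounds, provided that $\Delta$ and $f$ exceed a fixed power of $\log(\Delta f)$.
\item[(b)] In $2k^2$ rounds, the approximation ratio for \domset on graphs of maximum degree $\Delta$ is $\Omega(\Delta^{1/(2k+3)}/k^2)$. A polylogarithmic ratio takes $\Omega((\log\Delta/\log\log\Delta)^2)$ rounds as a function of $\Delta$, and $\Omega((\log n/\log\log n)^{2/3})$ rounds as a function of $n$.
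\end{enumerate}
\end{result}

The previous lower bounds were $\Omega(\log\Delta/\log\log\Delta)$ and $\Omega(\sqrt{\log n/\log\log n})$~\cite{KMW16,CL21}. On the algorithmic side, $O(k^2)$ rounds suffice for ratio $O(k\Delta^{2/k}\log\Delta)$~\cite{KW05}, and $O(\log^2\Delta)$ rounds suffice for ratio $O(\log\Delta)$~\cite{KMW06}.

\paragraph{What remains open.}
When both $\Delta$ and $f$ are polynomial in $n$, we improve on $\log^{3/2}n$ only by a $\sqrt{\log\log n}$ factor. Whether the exponent $3/2$ can be lowered remains open, and Result~\ref{res:lb} is not an MPC lower bound. It does show that an algorithm made of phases of locality $\rho$ needs $\log\Delta\log f/\rho$ phases, up to $\log\log$ factors. For $\rho=\sqrt{\log(\Delta f)}$ and $\log f\ge\sqrt{\log\Delta}$, this matches Result~\ref{res:mpc}(a). In that range, a polynomial improvement must therefore go beyond a square-root speed-up of a local algorithm.

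\subsection{Further Related Work}

\paragraph{Sparsification in MPC.}
Combining sampling with graph exponentiation~\cite{LW10} goes back to~\cite{GU19,Ona18}. The resulting $\ho(\sqrt{\log n})$ bound has been improved for fixed-threshold peeling problems, and similar progress for matching and \setcover is posed as an open problem in~\cite{MPS26}. Pipelined exponentiation, which we use for Result~\ref{res:mpc}(d), appears in~\cite{GGJ20}.

\paragraph{Other models.}
Both loops of the greedy algorithm have been sparsified in local computation algorithms~\cite{GMRV20,MRRS26}. Streaming algorithms use element sampling to trade passes for space~\cite{HIMV16,IMR17}, and that trade-off is now known to be tight~\cite{AS26}. The $\log\log n$ factor in Result~\ref{res:mpc}(c) comes from the same idea; what we add there is the dependence on $\min\{\Delta,f\}$. Algorithm~\ref{alg:fast} adapts the raise-or-wait rule of~\cite{BCS17,BEKS19} for distributed vertex cover. Our lower bound follows the indistinguishability-and-lifting method of~\cite{KMW16}, with a different family of instances.

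\subsection{Outline}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} presents the algorithms and the main ideas. Section~\ref{sec:approx} bounds the approximation ratios, and Section~\ref{sec:mpc} gives the MPC implementations. Section~\ref{sec:lb} proves the lower bound and can be read on its own.

\section{Preliminaries}\label{sec:prelim}

The input is $G=(S\cup T,E)$, where $S$ holds the sets, $T$ holds the elements, and no vertex is isolated. A set $s$ has a weight $w_s>0$ that fits in a machine word, and $\OPT$ is the least weight of a cover. We assume that $\Delta,f\ge2$ and that $n$ exceeds a sufficiently large constant. Logarithms are natural unless a base is given, $\tO(\cdot)$ hides $\mathrm{poly}\log n$ factors, and ``whp'' means with probability $1-n^{-c}$ for any desired constant $c$.

\paragraph{Prices and loads.}
Let $c_e=\min_{s\ni e}w_s$. Our algorithms give each uncovered element a \emph{price} $y_e$. The \emph{load} of a set is
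\[
L(s)=\sum_{e\in s\text{ uncovered}}y_e/w_s .
\]

\paragraph{Probability tools.}
We use the Chernoff bound in the following form. If $X$ is a sum of independent $[0,1]$-valued variables, $\E X\le\mu$ and $\eps\in(0,1]$, then $\Pr[|X-\E X|\ge\eps\mu]\le2e^{-\eps^2\mu/3}$.

Let $\Lambda=\log^3n$. In each step of an algorithm, every vertex $v$ draws a fresh uniform number $u_v\in(0,1]$. A sum $Z=\sum_vz_v$ of nonnegative terms is \emph{estimated} by
\[
\Est(Z)=\sum_{v:\ u_v\le\Lambda z_v}\max\{z_v,1/\Lambda\}.
\]
We say that the estimate \emph{reads} the vertices $v$ with $u_v\le\Lambda z_v$. In expectation it reads at most $\Lambda Z$ vertices.

\begin{lemma}\label{lem:est}
Fix $\eps\in(0,1)$, and suppose that the terms $z_v$ are independent of the numbers $u_v$. Then $|\Est(Z)-Z|\le\eps\max\{Z,1/\log n\}$ with probability $1-n^{-\omega(1)}$.
\end{lemma}
\begin{proof}
Split each term with $z_v\ge1/\Lambda$, which is deterministic, into pieces of size at most $1/\Lambda$. Then $\Lambda\,\Est(Z)$ is a sum of independent $[0,1]$-valued variables with mean $\Lambda Z$. Apply the Chernoff bound with $\mu=\Lambda\max\{Z,1/\log n\}\ge\log^2n$.
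\end{proof}

In the \emph{ideal run} of an algorithm, every estimate that violates this bound is replaced by the exact sum. Our algorithms make $\tO(n)$ estimates, so the real and ideal runs coincide whp.

\paragraph{MPC primitives.}
Sorting, aggregation by key, and copying records to the machines that request them take $O(1)$ rounds in the sub-linear regime~\cite{GSZ11}. Let $H$ be a directed graph whose arcs go between sets and elements. The \emph{$h$-hop tree} of an element is the tree of directed walks of length at most $2h$ that start there. Attaching $h$-hop trees to the leaves of an $h$-hop tree gives the $2h$-hop tree. This \emph{doubling} takes $O(1)$ rounds, as long as the new trees fit in the local and total space.

\section{Technical Overview}\label{sec:overview}

Algorithm~\ref{alg:main} is a weighted version of the sampling algorithm of~\cite{DDLM24}, with a growth parameter $\beta$. Throughout, $\eps\in(0,1/4]$ is a constant and $1+\eps\le\beta\le n$. An iteration of the outer loop is a \emph{level}, and an iteration of the inner loop is a \emph{step}. Steps are named by their pairs $(a,b)$.

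\begin{algorithm}[h]
\caption{Sampling algorithm for \setcover}\label{alg:main}
\begin{algorithmic}[1]
\Function{SetCover}{$G,\beta,\eps$}
\State $C\gets\emptyset$,\quad $J\gets\lceil\log_\beta\Delta\rceil$,\quad $I\gets\lceil\log_\beta(f/\eps^2)\rceil$
\For{$a=J$ \textbf{down to} $0$}
  \State $y_e\gets\beta^{-a}c_e$ for every uncovered $e$, and $Q\gets S$ \Comment{$Q$ holds the candidates}
  \For{$b=I$ \textbf{down to} $0$}
    \State Remove from $Q$ every $s$ with $\Est(L(s))<1-\eps$
    \State \emph{Sample} each set independently with probability $\beta^{-b}$
    \State Add the sampled sets of $Q$ to $C$, which covers their elements
  \EndFor
\EndFor
\State \Return $C$
\EndFunction
\end{algorithmic}
\end{algorithm}

For small $f$ we also use the \emph{frozen variant}, a sampled form of the primal-dual algorithm of~\cite{KVY94}. It sets $\beta=1+\eps$ and $I=0$. A covered element keeps its last price, and it continues to count in the loads.

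\subsection{Compressing Both Loops}
Step $(a,b)$ samples a $\beta^{-b}$ fraction of the sets, and its estimates read an $\tO(\beta^{-a})$ fraction of the elements. These choices are independent, so only an $\tO(\beta^{-a-b})$ fraction of the edges matter. Each such edge can be given $\beta^{a+b}$ space. This is enough to simulate about $\sqrt{a+b}$ steps at once, whereas the accounting in~\cite{DDLM24} gives about $\sqrt b$. When $I$ is small, we can also simulate several whole levels at once.

\subsection{Letting Sets Grow at Their Own Pace}
Algorithm~\ref{alg:main} loses a factor of $\beta$ because of its inner loop, so that loop cannot be shortened by increasing $\beta$. In Algorithm~\ref{alg:fast}, each set has its own rate $p_s$. The rate is multiplied by a large factor $K$, but only when enough elements of $s$ can absorb the increase. A level then has $O(\log n/\log\log n)$ steps.

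Here $\mu_s$ is the probability distribution on the uncovered elements of $s$ that is proportional to their prices. Estimates use $\eps=0.01$. An uncovered element is \emph{open} if $\hat X_e<4$, and \emph{closed} otherwise. An open element is \emph{idle} if $\hat\lambda_e<1/K$, and \emph{busy} otherwise.

\begin{algorithm}[h]
\caption{$O(\log\Delta)$-approximate algorithm with individual rates}\label{alg:fast}
\begin{algorithmic}[1]
\Function{SetCover}{$G$}
\State $C\gets\emptyset$,\quad $K\gets\lceil\log^{1/4}n\rceil$,\quad $\tau\gets\lceil\log_K(2f)\rceil+134K+1$
\For{$a=\lceil\log_2\Delta\rceil$ \textbf{down to} $0$}
  \State $y_e\gets2^{-a}c_e$ and $\hat X_e\gets0$ for every uncovered $e$
  \State For every $s$: $x_s\gets0$, and $p_s\gets1/f$ if $L(s)\ge1$, else $p_s\gets0$
  \For{$i=1$ \textbf{to} $\tau$}
    \State $x_s\gets x_s+p_s$ for every $s$
    \State $\hat\lambda_e\gets\Est(\sum_{s\ni e}p_s)$ and $\hat X_e\gets\hat X_e+\hat\lambda_e$ for every uncovered $e$
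    \For{\textbf{each} $s$ with $p_s>0$}
      \If{$\Est(\mu_s(\text{open}))<0.1$} $p_s\gets0$ \Comment{$s$ stops}
      \ElsIf{$\Est(\mu_s(\text{idle}))\ge0.05$} $p_s\gets Kp_s$ \Comment{$s$ jumps}
      \Else{} leave $p_s$ unchanged \Comment{$s$ waits}
      \EndIf
    \EndFor
  \EndFor
  \State Add each $s$ to $C$ independently with probability $1-e^{-x_s}$
\EndFor
\State \Return $C$ together with a cheapest set for each uncovered element
\EndFunction
\end{algorithmic}
\end{algorithm}

\subsection{The Lower Bound}
Our hard instance has element types $T_1,T_2,\dots$ that can be recognized only one after another. The type $T_{a+1}$ looks like the later types until one notices that it avoids a certain family of sets $X_a$. In turn, $X_a$ looks like the other families until one recognizes $T_a$.

To keep $X_a$ a bad choice for the last type, the degrees into consecutive families must fall by a factor of $K$. This uses up the frequency after about $\log_Kf$ types. We then restart with sets and types that are $K$ times smaller, which can be done about $\log_K\Delta$ times.

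\section{Approximation Analysis of the Algorithms}\label{sec:approx}

This section concerns ideal runs.

\subsection{Algorithm~\ref{alg:main}}
In an ideal run, a set of load at least $1$ passes the test $\Est(L(s))\ge1-\eps$, and a set of load below $1-2\eps$ fails it.

\begin{lemma}\label{lem:load}
In Algorithm~\ref{alg:main}, all loads are less than $1$ at the end of each level, and all loads are at most $\beta$ at all times. The output is a cover.
\end{lemma}
\begin{proof}
Loads only decrease within a level. A set that ends a level with load at least $1$ has therefore passed every test of that level. It was then chosen in the step with $b=0$, so its load is $0$, a contradiction. Initially $L(s)\le\Delta\beta^{-J}\le1$, and between levels the loads grow by a factor of $\beta$. Finally, an element that is uncovered after level $0$ would give its cheapest set load at least $1$.
\end{proof}

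The next lemma plays the role of the set sampling lemma of~\cite{DDLM24}. It allows the probability to grow in every step and by any factor. The argument resembles the analysis of exponential shifts in~\cite{MPX13}.

\begin{lemma}\label{lem:overlap}
Let $M_{e,a}$ be the number of sets containing $e$ that are chosen in the step in which $e$ becomes covered, if that step is in level $a$. Otherwise let $M_{e,a}=0$. Then
\[
\E[M_{e,a}]\le\beta\Pr[e\text{ becomes covered in level }a]+\eps(\beta-1)\Pr[e\text{ is uncovered when level }a\text{ starts}].
\]
\end{lemma}
\begin{proof}
Write $p_b=\beta^{-b}$. Let $n_b$ be the number of candidates that contain $e$ after the tests of step $(a,b)$, and put $n_b=0$ if $e$ is already covered. Then $\E[M_{e,a}]=\sum_b\E[p_bn_b]$. The term $b=I$ is bounded by the second summand of the claim, because $p_If\le\eps^2\le\eps(\beta-1)$.

For $b\ge1$, condition on everything up to and including the tests of step $(a,b)$. We have $n_{b-1}\le n_b$, and $n_{b-1}=0$ if one of the $n_b$ candidates is sampled. So the conditional expectation of $p_{b-1}n_{b-1}$ is at most $\beta\, p_bn_b(1-p_b)^{n_b}$. This is at most $\beta$ times the probability that exactly one of the candidates is sampled, in which case $e$ becomes covered in this step. Summing over $b$ gives the first summand.
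\end{proof}

\begin{lemma}\label{lem:ratio}
Algorithm~\ref{alg:main} satisfies $\E[w(C)]\le\frac{\beta(1+\eps)}{1-2\eps}\,\Gamma\cdot\OPT$ with $\Gamma=1+(\beta-1)J$. For unit weights, this also holds with $\Gamma=\beta H_\Delta$.
\end{lemma}
\begin{proof}
Let $y^*_e$ be the price of $e$ when it becomes covered. A chosen set has load at least $1-2\eps$, so $(1-2\eps)w(C)\le\sum_{e,a}\beta^{-a}c_eM_{e,a}$. The prices of $e$ over the levels in which it starts uncovered sum to at most $y^*_e\beta/(\beta-1)$. Hence Lemma~\ref{lem:overlap} gives
\[
(1-2\eps)\,\E[w(C)]\le\beta(1+\eps)\,\E\Big[\sum_ey^*_e\Big].
\]
It remains to show that $\sum_{e\in s}y^*_e\le\Gamma w_s$ for every set $s$, since we can then sum over an optimal cover.

The initial prices in $s$ sum to at most $w_s$. By Lemma~\ref{lem:load}, each of the $J$ price increases adds at most $(\beta-1)w_s$ to this sum. For unit weights, let $e$ be the $k$-th last element of $s$ to be covered. At least $k$ elements of $s$ are uncovered when the level of $e$ starts, so $ky^*_e\le\beta$. Summing over $k$ gives $\beta H_\Delta$.
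\end{proof}

\begin{lemma}\label{lem:frozen}
The frozen variant keeps all loads at most $\beta$ and outputs a cover with $w(C)\le\frac{1+\eps}{1-2\eps}f\cdot\OPT$.
\end{lemma}
\begin{proof}
After each level, a set either has load below $1$, or it is in $C$ and its load never changes again. So the loads stay at most $\beta$, and the final prices satisfy $\sum_ey_e\le\beta\cdot\OPT$. In level $0$, the cheapest set of each uncovered element has load at least $1$ and is chosen. Finally, $(1-2\eps)w(C)\le\sum_{s\in C}\sum_{e\in s}y_e\le f\sum_ey_e$.
\end{proof}

\subsection{Algorithm~\ref{alg:fast}}
Fix a level, and let $U$ be the set of elements that are uncovered at its start. Let $p_s^i$ be the rate added to $x_s$ in step $i$. Put $\lambda_e^i=\sum_{s\ni e}p_s^i$ and $X_e^i=\lambda_e^1+\dots+\lambda_e^i$.

Since $\tau\le\log n$, after step $i$ we have $|\hat X_e-X_e^i|\le0.01(X_e^i+1)$. Together with the accuracy of $\hat\lambda_e$, this shows that in step $i$
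\begin{equation}\label{eq:status}
e\text{ closed}\Rightarrow X_e^i\ge3,\qquad e\text{ open}\Rightarrow X_e^i\le5,\qquad e\text{ idle}\Rightarrow\lambda_e^i\le2/K .
\end{equation}
The estimates of $\mu_s$ are correct up to $\pm0.01$. So a stopping set has $\mu_s(\text{open})\le0.11$, a jumping set has $\mu_s(\text{idle})\ge0.04$, and a waiting set has $\mu_s(\text{open})\ge0.09$ and $\mu_s(\text{busy})\ge0.03$.

\begin{lemma}\label{lem:level}
Every set with $L(s)\ge1$ stops within $\tau$ steps, and $\sum_sw_sx_s\le251\sum_{e\in U}y_e$ at the end of the level.
\end{lemma}
\begin{proof}
A jumping set contains an idle element, so by~\eqref{eq:status} its new rate is at most $2$. Hence a set jumps at most $\log_K(2f)$ times. An element is busy in at most $4K$ steps, so a set waits at most $4K/0.03\le134K$ times. This proves the first claim.

Every set with a positive rate has $w_s\le\sum_{e\in s\cap U}y_e$. So the first step costs at most $\sum_{e\in U}y_e$. We charge the cost $w_sp_s^{i+1}$ of step $i+1$ as follows. If $s$ jumped in step $i$, we charge the elements of $s$ that were idle in step $i$. If $s$ waited, we charge those that were open. In both cases they have $\mu_s$-mass at least $0.04$, so it suffices to charge $25\,y_ep_s^{i+1}$ to each such $e$.

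Let $i^*$ be the last step in which $e$ is open. The rates charged to $e$ for the steps up to $i^*$ sum to at most $X_e^{i^*}\le5$. If $e$ is idle in step $i^*$, the rates charged for step $i^*+1$ sum to at most $K\lambda_e^{i^*}\le2$. If $e$ is busy, only waiting sets charge it, and their rates sum to at most $\lambda_e^{i^*}\le5$. Later steps charge nothing to $e$, so it pays at most $250\,y_e$.
\end{proof}

\begin{lemma}\label{lem:fastratio}
Algorithm~\ref{alg:fast} outputs a cover of expected weight $O(\log\Delta)\cdot\OPT$.
\end{lemma}
\begin{proof}
A closed element stays uncovered with probability at most $e^{-3}$. So if $L(s)\ge1$ at the start of a level, the expected load of $s$ at its end is at most $(0.11+e^{-3})L(s)\le L(s)/4$. The expected load at the start of the next level is therefore at most $2(\E[L(s)]/4+1)$. By induction, $\E[L(s)]\le4$ at the start of every level.

Summing over an optimal cover gives $\E[\sum_{e\in U}y_e]\le4\,\OPT$. By Lemma~\ref{lem:level} and $1-e^{-x}\le x$, each level costs $O(\OPT)$ in expectation. In level $0$ we have $y_e=c_e$, so the sets added at the very end cost at most $4\,\OPT$ in expectation.
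\end{proof}

\section{MPC Algorithms}\label{sec:mpc}

Let $\gamma=\delta/10$. Our implementations \emph{abort} when one of the size bounds below fails, so they never exceed their space.

\subsection{From expectation to high probability}

\begin{lemma}\label{lem:amplify}
Suppose that the ideal run outputs a cover of expected weight at most $\alpha\cdot\OPT$, and that the implementation aborts with probability $o(1)$. Then $O(\log n)$ parallel runs give a $(1+\eps)\alpha$-approximation whp.
\end{lemma}
\begin{proof}
By Markov's inequality, the ideal run has weight at most $(1+\eps)\alpha\cdot\OPT$ with probability at least $\eps/(1+\eps)$. So a real run finishes with such a cover with probability at least $\eps/2$. Return the cheapest output that is a cover.
\end{proof}

\subsection{Algorithm~\ref{alg:main} in the sub-linear space regime}

Everything in this subsection applies also to the frozen variant, for which we assume $f\le\log^4n$. We divide the steps into \emph{phases}. A \emph{short phase of length $r$} consists of $r$ consecutive steps of one level. A \emph{long phase of length $r$} consists of $r$ consecutive levels. We write $\rho=O(\log^2n)$ for the number of steps in a phase.

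\paragraph{Executing a single phase.}
We draw all randomness of the phase in advance. Let $U$ be the set of elements that are uncovered when the phase starts. An element of $U$ is \emph{relevant} if $u_e\le\Lambda\beta^{-a}$ in some step $(a,b)$ of the phase. Since $c_e\le w_s$, the estimates read no other elements of $U$. A set is \emph{relevant} if it is a candidate when the phase starts and is sampled in some step of the phase. No other set can be chosen. (If the phase starts a level, all sets are candidates.)

The \emph{sampled graph} $H$ has an arc $e\to s$ whenever $e\in s$ and both are relevant. It also has the arc $s\to e$ if, in addition, $u_e\le\Lambda\beta^{-a}c_e/w_s$ in some step $(a,b)$ of the phase. We label vertices with their weights or values $c_e$ and with their randomness. In the frozen variant, we also label each set with the contribution of the elements outside $U$ to each of its estimates.

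Whether a relevant element is covered in a given step depends only on which of its out-neighbors have been chosen by then. Whether a relevant set is chosen in a given step depends only on its label and on the times, before that step, at which its out-neighbors became covered. By induction, the $\rho$-hop tree of a relevant element determines whether and when it becomes covered in the phase.

Once these times are known, every set computes all its estimates and decisions for the phase by aggregation. Then every element learns whether and when it became covered. Both updates take $O(1)$ rounds and $\tO(m)$ space.

\begin{lemma}\label{lem:sparse}
Consider a phase of length $r$ in the ideal run, with last step $(a,b)$.
\begin{enumerate}
\item[(i)] Whp all out-degrees in $H$ are at most $\beta^r\log^6n$ if the phase is short, and at most $\beta^{r+I}\log^6n$ if it is long.
\item[(ii)] The expected number of arcs in $H$ is $\tO(m\beta^{-a-b})$.
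\end{enumerate}
\end{lemma}
\begin{proof}
Condition on the state at the start of the phase. By Lemmas~\ref{lem:load} and~\ref{lem:frozen}, the elements of $U$ contribute at most $\beta$ to each load at that time. At the prices of any level of the phase they would contribute at most $\beta^r$. So a set has expected out-degree at most $\rho\Lambda\beta^r$, and the Chernoff bound applies.

An element has out-degree at most $f$. This suffices for long phases, because $f\le\beta^I$, and for the frozen variant. Now consider a short phase with first step $(a,b')$. Whp every $e\in U$ lies in at most $\Lambda\beta^{b'+1}$ candidates when the phase starts. For $b'=I$, this follows from $f\le\beta^I$. For $b'<I$, an element with more candidates survives the previous step with probability at most $e^{-\Lambda}$. Each candidate is relevant with probability at most $r\beta^{-b'+r-1}$. So the expected out-degree of $e$ is at most $r\Lambda\beta^r$, and the Chernoff bound applies again.

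For (ii), an element is relevant with probability at most $\rho\Lambda\beta^{-a}$. Independently, a set is relevant with probability at most $\rho\beta^{-b}$.
\end{proof}

We abort if (i) fails, or if the number of arcs exceeds the bound in (ii) by a factor of $\log^3n$. There are $O(\log^2n)$ phases, so by Markov's inequality we abort with probability $o(1)$.

\begin{lemma}\label{lem:simulate}
Algorithm~\ref{alg:main} can be executed in $\ho(R(J+1,I+1))$ rounds in the sub-linear regime with $\tO(m)$ total space, aborting with probability $o(1)$.
\end{lemma}
\begin{proof}
Let $D$ be the out-degree bound of Lemma~\ref{lem:sparse}. Only elements with an outgoing arc collect trees. After $O(\log\log n)$ doublings they hold trees of at least $\rho$ and fewer than $2\rho$ hops, with at most $2D^{4\rho}$ nodes each.

\paragraph{Near-linear total space.}
We choose the phases so that
\begin{equation}\label{eq:budget}
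D^{4\rho}\le\beta^{\gamma x},\qquad\text{where $x$ is the sum of the two indices of the last step.}
\end{equation}
By Lemma~\ref{lem:sparse}(ii), the trees then take $\tO(m)$ space in total. Moreover $\beta^{I+J}\le\beta^2\Delta f/\eps^2\le n^5$, so each tree takes $\tO(n^{\delta/2})$ space.

Put $B=I+1$, $\kappa=\max\{1,6\log\log n/\log\beta\}$ and $\theta=32\kappa/\gamma=O(\log\log n)$. Then $D\le\beta^{2\kappa r}$ for short phases, and $D\le\beta^{2\kappa(r+B)}$ for long phases.
\begin{itemize}
\item At the start of a level $a\ge\theta B^2$, we run a long phase of length
\[
r=\Big\lfloor\min\Big\{\sqrt{a/(\theta B)},\ a/(\theta B^2)\Big\}\Big\rfloor\ge1 .
\]
Here $\rho=rB$ and $x\ge a/2$. Condition~\eqref{eq:budget} holds because $8\kappa rB(r+B)\le16\kappa a/\theta=\gamma a/2$.
\item In a level $a<\theta B^2$, at step $(a,b)$ we run a short phase of length $r=\lfloor\sqrt{(a+b)/\theta}\rfloor$, cut off at the end of the level. Here $\rho=r$ and $x\ge(a+b)/2$. Condition~\eqref{eq:budget} holds because $8\kappa r^2\le\gamma(a+b)/4$. If $r=0$, we execute one step directly in $O(1)$ rounds and count it as a phase.
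\end{itemize}

\paragraph{Round complexity.}
Let $A\le\min\{J+1,\theta B^2+1\}$ be the number of levels handled by short phases. Except for the last phase of each level, a phase containing step $(a,b)$ has length $\Omega(\sqrt{(a+b+1)/\theta})$. So the number of short phases is at most
\[
A+O(\sqrt\theta)\sum_{a<A}\sum_{b<B}\frac1{\sqrt{a+b+1}}
=O\Big(A+\frac{\sqrt\theta\,AB}{\sqrt{A+B}}\Big)=O\Big(\frac{\sqrt\theta\,AB}{\sqrt{A+B}}\Big).
\]
The last equality uses $A+B=O(\theta B^2)$. The final expression increases with $A$. It is therefore both $O(\theta B^2)$ and $O(\sqrt\theta\,(J+1)B/\sqrt{J+1+B})$.

For $z\ge\theta B^2$, at most $O(\sqrt{\theta zB}+\theta B^2)$ long phases start at levels in $[z,2z)$. Summing over dyadic ranges gives $O(\sqrt{\theta JB}+\theta B^2\log J)$ long phases. They occur only if $J\ge B^2$, and then $B^2=O(R(J+1,B))$. Each phase takes $O(\log\log n)$ rounds.
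\end{proof}

\begin{theorem}\label{thm:H}
Fix $\eps>0$. In the sub-linear regime with $\tO(m)$ total space, a $(1+\eps)(1+\log\Delta)$-approximation of weighted \setcover can be computed whp in $\ho(R(\log\Delta,\log f))$ rounds. For unit weights, the ratio is $(1+\eps)H_\Delta$.
\end{theorem}
\begin{proof}
Take $\beta=1+\eps$. Then $J=O(\log\Delta)$, $I=O(\log f)$ and $1+(\beta-1)J\le(1+\eps)(1+\log\Delta)$. Combine Lemmas~\ref{lem:ratio}, \ref{lem:amplify} and~\ref{lem:simulate}, and rescale $\eps$.
\end{proof}

\begin{theorem}\label{thm:f}
Fix $\eps>0$. In the sub-linear regime with $\tO(m)$ total space, a $(1+\eps)f$-approximation of weighted \setcover can be computed whp in $\ho(1+\sqrt{\log\Delta/\log f})$ rounds.
\end{theorem}
\begin{proof}
If $f\le\log^4n$, use the frozen variant. By Lemmas~\ref{lem:frozen}, \ref{lem:amplify} and~\ref{lem:simulate}, it gives the claimed ratio, after rescaling $\eps$, in $\ho(\sqrt{\log\Delta})$ rounds. This is the claimed bound because $\log f=\ho(1)$.

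Otherwise take $\beta=f^{1/4}>\log n$. Then $I=O(1)$ and $J=O(1+\log\Delta/\log f)$, so the round complexity is $\ho(\sqrt{J+1})$. By Lemmas~\ref{lem:ratio} and~\ref{lem:amplify}, the ratio is $O(\beta^2J)=O(f^{3/4})$, which is less than $f$.
\end{proof}

\subsection{Algorithm~\ref{alg:main} in the nearly-linear space regime}

\begin{theorem}\label{thm:linear}
Fix $\eps>0$. With $\tO(n)$ space per machine and $\tO(m)$ total space, a $(1+\eps)H_\Delta$-approximation of unweighted \setcover can be computed whp in $O(1+\log\min\{\Delta,f\}/\log\log n)$ rounds.
\end{theorem}
\begin{proof}
Take $\beta=1+\eps$ and use only long phases. We execute a phase in $O(1)$ rounds by sending $H$ to one machine.

Consider a phase on the levels $a,\dots,a'=a-r+1$. By Lemma~\ref{lem:load}, at most $n\min\{f,\beta^{a+1}\}$ edges are incident to $U$. Each element is relevant with probability $\tO(\beta^{-a'})$. So the expected number of arcs in $H$ is $\tO(n)\cdot\min\{f\beta^{-a'},\beta^r\}$.

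This is $\tO(n)$ for a first phase that consists of all levels $a$ with $\beta^a\ge f$. It is also $\tO(n)$ for any phase of length at most $\lceil\log_\beta\log n\rceil$. Only $O(\log\min\{\Delta,f\})$ levels remain after the first phase. We abort on oversized graphs as before, apply Lemmas~\ref{lem:ratio} and~\ref{lem:amplify}, and rescale $\eps$.
\end{proof}

\subsection{Algorithm~\ref{alg:fast} in the sub-linear space regime}

\begin{theorem}\label{thm:fast}
In the sub-linear regime with $\tO(m)$ total space, an $O(\log\Delta)$-approximation of weighted \setcover can be computed whp in $O(\log^{3/2}n/\sqrt{\log\log n})$ rounds.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:fastratio} and~\ref{lem:amplify}, it suffices to implement Algorithm~\ref{alg:fast}. Fix a level $a$. We compute the loads exactly and draw the numbers $u_v^i$ for all steps $i\le\tau$.

Call an uncovered element \emph{relevant} if $u_e^i\le\Lambda2^{-a}$ for some $i$. If $L(s)\ge1$, then $\mu_s(e)\le2^{-a}$, so sets read only relevant elements. The other elements do not affect $x$, and we ignore them until the rounding. The expected number of relevant elements is $\tO(n2^{-a})$. We abort if this bound is exceeded by a factor of $\log^3n$.

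\paragraph{The sampled graphs.}
Put $p_s^0=p_s^1$, and regard all elements as open at time $0$. For a time $t\ge0$ and a horizon $h\ge1$, let $H(t,h)$ be the following graph on the sets and the relevant elements.
\begin{itemize}
\item There is an arc $s\to e$ if $L(s)\ge1$, $e\in s$ and $u_e^i\le\Lambda\mu_s(e)$ for some $i\le\tau$.
\item There is an arc $e\to s$ if $e\in s$, $e$ is open after step $t$, and $u_s^i\le\Lambda K^{i-t}p_s^t$ for some step $i\in(t,t+h]$.
\end{itemize}
This graph is known after step $t$. A rate grows by a factor of at most $K$ per step, which has two consequences. First, $H(t,h)$ contains every arc along which a set or an open relevant element reads in the steps $t+1,\dots,t+h$. So the $h$-hop tree of a relevant element, labeled with the current states and the randomness, determines its status in all these steps. Second, $H(t+r,h)\subseteq H(t,h+r)$ for all $r\ge0$.

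A set has expected out-degree at most $\tau\Lambda$. An element that is open after step $t$ has $\sum_{s\ni e}p_s^t\le5$, by~\eqref{eq:status} if $t\ge1$ and trivially if $t=0$. The numbers $u_s^i$ with $i>t$ are independent of the state at time $t$, so its expected out-degree is at most $5\tau\Lambda K^h$. Hence whp the out-degrees are at most $\log^5n$ for sets and at most $K^h\log^5n$ for elements. We abort otherwise.

\paragraph{Pipelining.}
Let $r$ be the largest power of two with $(\log n)^{11r^2}\le2^{\gamma a}$. If there is none, then $a=O(\log\log n)$, and we execute the steps one by one. Otherwise we execute them in blocks of $r$ steps and maintain the following invariant at the start $t$ of each block:
\begin{center}
for $k=0,\dots,\log_2r$, every relevant element stores its $(r/2^k)$-hop tree in $H(t,(k+1)r)$.
\end{center}
The $k$-th tree branches by a factor of at most $(\log n)^{11(k+1)r}$ per hop. Since $(k+1)/2^k\le1$, it has $O((\log n)^{11r^2})=O(2^{\gamma a})$ nodes. So each tree fits on a machine, and all trees together take $\tO(n)$ space. We establish the invariant at $t=0$ with $O(\log\log n)$ doublings, for all $k$ in parallel.

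A block is executed as follows. Each relevant element computes its status in the next $r$ steps from its $0$-th tree. Each set then computes its rates for these steps by aggregation, and we copy the new states to the nodes of all stored trees. For each $k<\log_2r$, we prune the $(k+1)$-st tree from $H(t,(k+2)r)$ to its subgraph $H(t+r,(k+1)r)$. We then double it, which gives the new $k$-th tree. The last tree has one hop and is built from scratch. All of this takes $O(1)$ rounds.

\paragraph{Round complexity.}
Level $a$ takes $O(\tau\sqrt{\log\log n/(a+1)}+\log\log n)$ rounds. There are $O(\log n)$ levels, and $\tau=O(\log n/\log\log n)$. The total is
\[
O\big(\tau\sqrt{\log n\log\log n}+\log n\log\log n\big)=O\big(\log^{3/2}n/\sqrt{\log\log n}\big).\qedhere
\]
\end{proof}

\section{Lower Bound in the \local Model}\label{sec:lb}

In the \local model, the vertices of $G$ have distinct identifiers. In each round they exchange messages of any size with their neighbors, and at the end each set decides whether to join the cover. An algorithm may be randomized and may know $n$, $\Delta$ and $f$. It has ratio $\alpha$ if it always outputs a cover and the expected size of the cover is at most $\alpha\cdot\OPT$. The definitions for \domset are analogous. In this section, $I$, $J$ and $K$ are free parameters.

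\begin{theorem}\label{thm:lb}
Let $I,J\ge1$, $N=IJ$ and $K\ge5N$ be integers. There is an unweighted \setcover instance with $\Delta\le K^{J+2}$, $f\le K^{I+1}$ and $n\le K^{O(N(I+J))}$ on which every $2N$-round algorithm has ratio at least $K/(N+2)$.

There is also a graph of maximum degree at most $K^{I+J+3}$, with the same bound on $n$, on which every $2N$-round algorithm for \domset has ratio at least $K/(2N+4)$.
\end{theorem}

\subsection{The instance}
We first describe the incidence graph as a multigraph. Define
\[
\lev(a)=\lceil a/I\rceil\quad(0\le a\le N+1),\qquad g_j=K^{J+2-j}\quad(0\le j\le J+1).
\]
The elements are divided into \emph{types} $T_1,\dots,T_{N+2}$ with $|T_b|=\nu\,g_{\lev(b-1)}$, for a scale $\nu$ chosen below. The sets are divided into \emph{families}, and every family has a level. All sets of level $j\in\{1,\dots,J+1\}$ will have size
\[
q_j=g_j+\frac1K\sum_{b:\ \lev(b-1)>j}g_{\lev(b-1)} .
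\]
This is an integer in $[g_j,2g_j]$, and $q_{J+1}=K$. Let $z=K^{I+J+3}$ and $\nu=z\prod_jq_j$.

For $1\le a\le N$, put $k_a=I\cdot\lev(a)-a$ and $d_a=K^{k_a+1}$. Within each level $1,\dots,J$, the numbers $d_a$ are $K^I,\dots,K^2,K$. We write $D$ for their sum.

\paragraph{Mixed families.}
For $1\le a\le N$, the family $X_a$ has level $j=\lev(a)$ and consists of $\nu Kd_a$ sets. It is joined to the following types by biregular multigraphs.
\begin{itemize}
\item For each $b\ge a+2$, every set has $g_{\lev(b-1)}/K$ elements of $T_b$, and every element of $T_b$ lies in $d_a$ sets.
\item Every set has $(K-k_a)g_j/K$ elements of $T_a$, and every element of $T_a$ lies in $(K-k_a)d_a\,g_j/g_{\lev(a-1)}$ sets.
\end{itemize}
These numbers are integers, and in each case the edge counts on the two sides agree. Exactly $k_a$ indices $b\ge a+2$ have $\lev(b-1)=j$, so every set of $X_a$ has size $q_j$. The degree of $T_a$ into $X_a$ is at most $d_a$ if $a$ is the first index of its level. Otherwise it is at most $Kd_a=d_{a-1}$.

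\paragraph{Pure families.}
For $1\le j\le J+1$, let $\ell_{j,b}$ be $D$ minus the degree of an element of $T_b$ into the mixed families of level $j$. Then $\ell_{J+1,b}=D$. For $j\le J$, the degrees above give
\[
\begin{array}{ll}
\ell_{j,b}\ge0&\text{if } b\le(j-1)I+1,\\
\ell_{j,b}\ge1&\text{if }(j-1)I+2\le b\le jI+1,\\
\ell_{j,b}=0&\text{if } b\ge jI+2 .
\end{array}
\]
In the middle case, $T_b$ avoids $X_{b-1}$, and if $b\le jI$ it has degree at most $d_{b-1}$ into $X_b$. So its total degree is at most $D-d_b$ for $b\le jI$, and it equals $D-K$ for $b=jI+1$.

The family $P_{j,b}$ has level $j$ and consists of $\ell_{j,b}$ partitions of $T_b$ into sets of size $q_j$. Thus \emph{every element lies in exactly $D$ sets of each level $1,\dots,J+1$}. Finally, level $0$ has a single family $P_{0,1}$, which is a partition of $T_1$ into sets of size $g_0$.

The set sizes are at most $g_0=K^{J+2}$, and the frequencies are at most $(J+1)D+1\le K^{I+1}$. For every $b$, the family $P_{\lev(b-1),b}$ contains a partition of $T_b$ into at most $\nu$ sets. Hence
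\begin{equation}\label{eq:opt}
\OPT\le(N+2)\nu .
\end{equation}

\paragraph{Guards.}
For \domset only, we split each family into groups of $z$ sets and add a \emph{guard} vertex adjacent to the sets of each group. The number of guards is $|S|/z\le K^{I+1}|T|/z\le(N+2)\nu$. Together with the cover from~\eqref{eq:opt}, they form a dominating set of size at most $(2N+4)\nu$.

\paragraph{Removing short cycles.}
The multigraph is bipartite and has maximum degree at most $z$. By K\H{o}nig's theorem, it has a proper edge coloring with $z$ colors. Erd\H{o}s and Sachs~\cite{ES63} showed that for all $z\ge3$ and $g\ge3$ there is a $z$-regular graph of girth at least $g$ on $z^{O(g)}$ vertices. Let $W$ be the bipartite double cover of such a graph for $g=4N+4$, and color its edges properly with $z$ colors as well.

Replace each vertex $v$ of our multigraph by the vertices $(v,w)$ with $w\in V(W)$. For each edge $vv'$ and each $w$, join $(v,w)$ to $(v',w')$, where $ww'$ is the edge at $w$ that has the color of $vv'$. A cycle in the new graph projects to a non-backtracking closed walk in $W$. So the new graph is simple and has girth at least $4N+4$.

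This operation preserves all degrees between types and families, and it maps partitions to partitions. The new graph therefore fits the description above, with $\nu$ multiplied by $|V(W)|$. It has $K^{O(N(I+J))}$ vertices. From now on we work with this graph.

\subsection{Indistinguishability}
Let $\chi_0(v)$ record whether $v$ is an element, a set or a guard. Let $\chi_{t+1}(v)$ consist of $\chi_0(v)$ and the multiset of the values $\chi_t$ on the neighbors of $v$. By induction, $\chi_{t+1}(v)$ determines $\chi_t(v)$.

Give \emph{rank} $b$ to the members of $T_b$, $X_b$ and $P_{j,b}$. Two elements are \emph{$r$-equivalent} if they have the same type, or if both have rank at least $r$. Two sets are \emph{$r$-equivalent} if they are in the same family, or if they have the same level and both have rank at least $r$.

\begin{lemma}\label{lem:colors}
For every $r\ge1$, $r$-equivalent elements have the same $\chi_{2r-2}$, and $r$-equivalent sets have the same $\chi_{2r-1}$.
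\end{lemma}
\begin{proof}
We use induction on $r$. The claim for elements is trivial when $r=1$.

Assume the claim for elements and $r$, and take two $r$-equivalent sets. They have equally many elements in each $r$-equivalence class. This is clear if they are in the same family. Otherwise they have the same size, and all their elements have rank at least $r$. Their guards, if present, have the same $\chi_{2r-2}$. This is trivial for $r=1$, and for $r\ge2$ it holds because all neighbors of the two guards are $(r-1)$-equivalent. So the two sets have the same $\chi_{2r-1}$.

Now take two $(r+1)$-equivalent elements. We show that they lie in equally many sets of each $r$-equivalence class, which implies that they have the same $\chi_{2r}$. This is clear if they have the same type, so suppose that both have rank at least $r+1$. Each of them lies in $d_a$ sets of $X_a$ for every $a\le r-1$, and in no pure set of rank less than $r$. Each also lies in $D$ sets of every level $j\ge1$, and in no set of level $0$. So in every level they lie in equally many sets of rank at least $r$.
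\end{proof}

\begin{lemma}\label{lem:views}
If $t\le2N+1$ and $\chi_t(v)=\chi_t(v')$, then the balls of radius $t$ around $v$ and $v'$ are isomorphic rooted trees, by an isomorphism that preserves $\chi_0$.
\end{lemma}
\begin{proof}
The girth bound makes both balls trees. We match them from the root downwards, so that matched vertices at depth $i$ have the same $\chi_{t-i}$. If $i<t$, two matched vertices have the same multiset of values $\chi_{t-i-1}$ on their neighbors. Their parents, if any, also have the same $\chi_{t-i-1}$. So their children can be matched.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Assign identifiers and port numbers uniformly at random, and let $x_v$ be the probability that a $2N$-round algorithm selects $v$. Put $P=P_{J+1,N+2}$ and $P'=P_{J+1,N+1}$. All sets of $P\cup P'$ are $(N+1)$-equivalent. By Lemmas~\ref{lem:colors} and~\ref{lem:views}, they all have the same value of $x$. Moreover $|P'|=K|P|$, because $|T_{N+1}|=K|T_{N+2}|$.

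The $\nu K$ elements of $T_{N+2}$ lie only in mixed sets and in sets of $P$. A mixed set contains exactly one of them, and a set of $P$ contains $K$ of them. All of them must be covered, so
\[
\nu K\le\sum_{s\text{ mixed}}x_s+K\sum_{s\in P}x_s=\sum_{s\text{ mixed}}x_s+\sum_{s\in P'}x_s .
\]
The right-hand side is at most the expected size of the output. Comparing with~\eqref{eq:opt} gives the ratio $K/(N+2)$ for some assignment of identifiers and ports.

For \domset, the elements of $T_{N+2}$ may also dominate themselves. This adds $\sum_{e\in T_{N+2}}x_e$ to the right-hand side, which is still at most the expected size of the output. The optimum is at most $(2N+4)\nu$.
\end{proof}

\begin{corollary}\label{cor:lb}
\begin{enumerate}
\item[(a)] Let $\alpha\ge1$ and $K=\lceil5\alpha\log\Delta\log f\rceil$. If $\Delta\ge K^3$ and $f\ge K^2$, then an $\alpha$-approximation of \setcover takes $\Omega(\log_K\Delta\cdot\log_Kf)$ rounds.
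\item[(b)] Every $2k^2$-round algorithm for \domset has ratio $\Omega(\Delta^{1/(2k+3)}/k^2)$. For every constant $c$, ratio $\log^c\Delta$ takes $\Omega((\log\Delta/\log\log\Delta)^2)$ rounds, and ratio $\log^cn$ takes $\Omega((\log n/\log\log n)^{2/3})$ rounds.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), take $J=\lfloor\log_K\Delta\rfloor-2$ and $I=\lfloor\log_Kf\rfloor-1$. Then $K\ge5\alpha N>\alpha(N+2)$.

For (b), take $I=J=k$ and $K=\lfloor\Delta^{1/(2k+3)}\rfloor$. If $K<5k^2$, the first claim is trivial, and otherwise Theorem~\ref{thm:lb} applies. The second claim follows with $k=\lfloor c'\log\Delta/\log\log\Delta\rfloor$ for a small constant $c'>0$.

For the last claim, take $K=\lceil\log^{c+1}n\rceil$ and $I=J=\lfloor c'(\log n/\log\log n)^{1/3}\rfloor$. The graph then has at most $n$ vertices. Taking disjoint copies only changes $\nu$, and it brings the number of vertices into $[n/2,n]$.
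\end{proof}

\end{document}
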